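\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{\Gamma}
\newcommand{\calk}{{\mathcal K}}
\newcommand{\calb}{{\mathcal B}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\Leg}{Leg}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Legendrian approximations and the finiteness problem for transverse knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider null-homologous knots of genus $g$ in a tight contact 3-manifold
with torsion Euler class. We prove that the transverse push-off is a bijection
between the Legendrian isotopy classes with rotation number $-2g-1$ and the
transverse isotopy classes. We also prove that in the standard contact
3-sphere every link type has only finitely many transverse representatives
with a given self-linking number, and we bound their number explicitly.
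In particular, a contact 3-manifold is the $n$-fold cyclic branched covering
of only finitely many transverse knots. This answers a question of Kegel and
Nonino.
\end{abstract}

\maketitle

\section{Introduction.}

A basic problem of contact topology is to measure how far the classical
invariants of a Legendrian or transverse knot are from determining it. For a
Legendrian knot these are the knot type, the Thurston--Bennequin number $\tb$
and the rotation number $\rot$. For a transverse knot they are the knot type
and the self-linking number $\slk$.

In the standard contact sphere they suffice for the unknot \cite{El}, and for
torus knots and the figure eight knot (see \cite{EH}). In general they do not:
the first transverse counterexamples are due to Birman and Menasco \cite{BM}
and to Etnyre and Honda \cite{EH2}. The classifications of twist knots
\cite{ENV} and of cables of positive torus knots \cite{ELT} show that the
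ambiguity can be arbitrarily large.

For Legendrian links the ambiguity is always {\em finite}, by a theorem of
Colin, Giroux and Honda \cite{CGH}. The work of Dynnikov and Prasolov
\cite{DP1} makes this effective. The transverse case does not follow formally.
Transverse knots are Legendrian knots modulo negative stabilization
\cite{EFM,EH}, so a single value of $\slk$ corresponds to infinitely many pairs
$(\tb,\rot)$, and each pair might contribute new classes. One can decide
algorithmically whether two given transverse links are isotopic \cite{DP2}, but
we know of no general finiteness statement in the literature. In overtwisted
manifolds finiteness fails \cite{Et}. Recently, Kegel and Nonino asked whether
infinitely many transverse knots in the standard sphere can even have
contactomorphic $n$-fold cyclic branched coverings \cite[Question 1.12]{KN}.

We show that the passage from Legendrian to transverse knots is completed at an
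explicit finite stage, which depends only on the genus. For an oriented knot
type $\calk$, let $\Leg(\calk,t,r)$ be the set of Legendrian isotopy classes
with $\tb=t$ and $\rot=r$. Let $\Tr(\calk,s)$ be the set of transverse isotopy
classes with $\slk=s$. Our main theorem reads as follows (cf. \ref{main}).

\vspace{2mm}

\noindent {\bf Theorem 1.} {\em Let $(M,\xi)$ be a closed tight contact
3-manifold with torsion Euler class, and let $\calk$ be a null-homologous knot
type of genus $g$. Then the negative stabilization and the transverse push-off
$$\Leg(\calk,t,r)\longrightarrow \Leg(\calk,t-1,r-1),\qquad
\Leg(\calk,t,r)\longrightarrow \Tr(\calk,t-r)$$
are surjective for $r\leq -2g$, and bijective for $r\leq -2g-1$.}

\vspace{2mm}

We add three comments.

\vspace{2mm}

(1) The hypothesis on the Euler class only makes $\rot$ and $\slk$ independent
of the Seifert surface. Parts (a) and (b) of \ref{main} do not use it.

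(2) For the stabilization map, the range of surjectivity is optimal up to one
unit in every genus $g\geq 1$, cf. \ref{sharp}. We do not know the optimal
range of injectivity.

(3) The tools come from the convex surface theory of Giroux, Kanda and Honda
\cite{Gi1,Ka,H1}. Destabilizing a knot along a boundary-parallel dividing arc
of a Seifert surface is a method of Etnyre and Honda \cite{EH}. Following a
surface through a sequence of bypasses is a method of Colin and Honda
\cite{Co,H2}. Our point is that a low rotation number forces three such arcs of
the same sign on {\em every} convex Seifert surface of genus $g$, while one
bypass can disturb only two of them.

\vspace{2mm}

Theorem 1 bounds the number of stabilizations in the theorem of \cite{EFM,EH}.

\vspace{2mm}

\noindent {\bf Corollary 1.} {\em Two knots in $\Leg(\calk,t,r)$ have
transversely isotopic push-offs if and only if they become Legendrian isotopic
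after $\max\{0,\,r+2g+1\}$ negative stabilizations.}

\vspace{2mm}

The surjectivity has a version for links, and this solves the finiteness
problem (cf. \ref{fin}). For an oriented link type $\calk$ in $S^3$, let $\mu$
be its number of components and $\chi$ the maximal Euler characteristic of a
Seifert surface. Let $\overline{\tb}(\calk^*)$ be the maximal
Thurston--Bennequin number of its mirror image.

\vspace{2mm}

\noindent {\bf Theorem 2.} {\em In the standard contact 3-sphere there are only
finitely many transverse isotopy classes of links of type $\calk$ with
self-linking number $s$. Each of them is represented by a grid diagram of size
$$N=\mu-\chi-s-\overline{\tb}(\calk^*).$$
In particular, if there are any, their number is at most $(N!)^2$.}

\vspace{2mm}

Together with the algorithm of \cite{DP2}, this allows one to list these
classes without repetitions. It also answers the question of Kegel and Nonino
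in the negative (cf. \ref{cov}).

\vspace{2mm}

\noindent {\bf Corollary 2.} {\em Fix $n\geq 2$. A closed contact 3-manifold is
the $n$-fold cyclic branched covering of only finitely many transverse knots in
the standard contact 3-sphere, up to transverse isotopy.}

\section{Convex Seifert surfaces}

\subsection{Conventions.}\label{conv}
Throughout, $\xi$ is a positive, cooriented, tight contact structure on a
closed oriented 3-manifold $M$. Links are oriented, and Seifert surfaces have
no closed components. The stabilization $S_\pm$ lowers $\tb$ by one and changes
$\rot$ by $\pm1$. The (positive) transverse push-off of a Legendrian link has
$\slk=\tb-\rot$.

Let $F$ be a Seifert surface with Legendrian boundary. We compute $\tb$ and
$\rot$ with respect to $F$, and we set
$$k(F):=\chi(F)-\rot(\partial F).$$
If $\partial F$ is a knot, the Bennequin--Eliashberg inequality
$\tb+|\rot|\leq-\chi(F)$ \cite{El} gives
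\begin{equation}\label{ben}
\tb(\partial F)\leq -k(F).
\end{equation}
A {\em weak isotopy} is a smooth isotopy of embedded surfaces whose boundaries
stay Legendrian. The boundary is allowed to move. A weak isotopy preserves $k$.

\subsection{Fact. Legendrian approximations.}\label{efm} \cite{EFM,EH}
{\em Every transverse link is transversely isotopic to the push-off of a
Legendrian link. Two Legendrian links have transversely isotopic push-offs if
and only if they become Legendrian isotopic after some negative stabilizations
of their components.}

\subsection{Convex surfaces.}\label{convex} (See \cite{Gi1,Ka,H1}.)
A surface $F$ with Legendrian boundary is {\em convex} if there is a contact
vector field $v$ positively transverse to it. Then $F=F\times\{0\}$ extends to
an embedding $F\times\R\subset M$, called an {\em invariant neighborhood},
on which
$$\xi=\ker(\beta+u\,dz).$$
Here $\beta$ is a 1-form on $F$, $u$ is a function on $F$, and $v=\partial_z$
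near $F$. [One fits the whole line $\R$ into $M$ by cutting off the Hamiltonian
of $v$ by a function of $z$. The new field differs from a multiple of $v$ by a
field along the characteristic foliation, which is tangent to $\partial F$.
This construction works with parameters.]

The contact condition is $u\,d\beta+\beta\wedge du>0$. The {\em dividing set}
$\G=\{u=0\}$ is a 1-manifold transverse to $\partial F$, and it cuts $F$ into
$F_\pm=\{\pm u\geq0\}$.

A {\em convex isotopy} is a weak isotopy together with a smooth family of
transverse contact vector fields. It carries the dividing set along. For a
fixed $F$ the possible fields $v$ form a convex set, so the choice of $v$ does
not matter up to convex isotopy.

\subsection{Some properties of convex surfaces.}\label{prop} \cite{Gi1,Ka,H1}
Let $-n_i$ be the twisting of $\xi$ relative to $F$ along the $i$-th component
of $\partial F$. Thus $\tb(\partial F)=-\sum n_i$. {\em For all the convex
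surfaces below we assume that every $n_i$ is at least $1$.}

\vspace{1mm}

(1) The $i$-th component has a {\em standard tube}. This is a neighborhood
$S^1\times D^2$, with coordinates $(\theta,\rho,z)$, in which
$$\xi=\ker\big(\cos(n_i\theta)\,d\rho+\sin(n_i\theta)\,dz\big).$$
Fix such tubes. Any Seifert surface with these twistings can be isotoped,
relative to its boundary, to a convex surface which meets each tube in the
annulus $\{z=0,\ \rho\geq0\}$, with $v=\partial_z$ in the tubes. We call such a
convex surface {\em collared}. The circles $\rho=\mathrm{const}$ in a collar
are Legendrian.

(2) If $F$ is convex, then the $i$-th component of $\partial F$ meets $\G$ in
$2n_i$ points, and
$$\rot(\partial F)=\chi(F_+)-\chi(F_-).$$

(3) Since $\xi$ is tight, no closed component of $\G$ bounds a disc in $F$.

\subsection{Lemma.}\label{collar}
{\em Every convex surface is convex isotopic to a collared one.}

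\begin{proof}
Near a boundary component choose collar coordinates $(\theta,\rho)$ and rescale
the contact form so that $u=\sin (n\theta)$. Put $\beta'=\cos(n\theta)\,d\rho$.
Choose the direction of $\theta$ so that $\beta'+u\,dz$ satisfies the same
contact inequality as $\beta+u\,dz$. Since $\partial F$ is Legendrian,
$d\rho\wedge(\beta'-\beta)=O(\rho)$.

Take a cut-off function $\lambda(\rho)$, equal to $1$ near $0$, with
$|\rho\lambda'(\rho)|$ small. The contact inequality is linear in $\beta$.
Hence all the forms
$$\beta+s\lambda\,(\beta'-\beta)+u\,dz\qquad(0\leq s\leq1)$$
are contact forms. They vanish on the curves $\partial F\times\{z\}$, so
Moser's vector field is tangent to these curves. It is also $\R$-invariant.
Its flow gives the convex isotopy.
\end{proof}

\subsection{Bypass layers.}\label{bypass}
We need only the following feature of a bypass attachment \cite[\S3.4]{H1}. The
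convex surfaces before and after the attachment are, up to convex isotopy, the
levels $F\times\{0\}$ and $F\times\{1\}$ of an embedding $F\times\R\subset M$
with Legendrian boundary curves $\partial F\times\{z\}$. On it, $\partial_z$ is
a contact vector field outside a compact subset of $U\times(0,1)$. Here $U$ is
a disc in the interior of $F$, namely a neighborhood of the attaching arc, and
the dividing set of $F\times\{0\}$ crosses $U$ in three parallel arcs. We call
this a {\em bypass layer}.

\subsection{Fact. Discretization of isotopies.}\label{discr} \cite{Co,Gi2,H2}
{\em Two weakly isotopic convex surfaces are connected by a finite sequence of
convex isotopies and of passages, in either direction, across bypass layers.}

\vspace{2mm}

This is usually stated for isotopies which fix a collar of the boundary. The
above form reduces to that one as follows. By \ref{collar}, assume that both
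ends of the isotopy $F_s$ are collared. By the Legendrian neighborhood theorem
with parameters, their tubes extend to a family of standard tubes along
$\partial F_s$. The framing defined by $F_s$ is homotopic to that of the tube.
So after a deformation $F_s$ meets the tube in a half-annulus
$\arg(\rho+iz)=a(s)$. The rotations
$$(\theta,\ \rho+iz)\longmapsto\big(\theta+a/n,\ e^{ia}(\rho+iz)\big)$$
preserve $\xi$, so we may turn the tubes until $a(s)=0$. Finally, extend the
motion of the tubes to an ambient contact isotopy, and pull $F_s$ back by it.
The collar is now fixed, and $F_1$ has changed only by a convex isotopy.

\section{The Legendrian link associated with a curve on a convex surface}

\noindent This section gives an explicit form of the Legendrian realization
principle of Kanda and Honda. We include the proofs, since we need the
realization to be both unique and local.

\subsection{Definitions.}\label{adm}
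Let $F$ be convex, with invariant neighborhood $F\times\R$. Near an interior
point of $\G$ the form $\beta$ does not vanish, so we can write $\beta=f\,dy$
with $f\neq0$. Put $x=u/f$. By the contact condition $(x,y)$ are local
coordinates, and
\begin{equation}\label{box}
\xi=\ker(dy+x\,dz),\qquad \G=\{x=0\},\qquad \beta/u=dy/x.
\end{equation}
We call a rectangle in such coordinates a {\em box}.

An {\em admissible curve} is a closed oriented 1-manifold $c$ in the interior
of $F$, transverse to $\G$, each of whose components meets $\G$. Two admissible
curves are {\em equivalent} if they are isotopic through admissible curves.

A {\em lift} of $c$ is a Legendrian link in $F\times\R$ which projects
diffeomorphically onto $c$. Along a lift one has $dz=-\beta/u$. Therefore $c$
has a lift if and only if

(i) $\beta|_c$ vanishes at the points of $c\cap\G$, so that $(\beta/u)|_c$ is
smooth; and

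(ii) the integral of $\beta/u$ over each component of $c$ is zero.

\noindent The lift of each component is unique up to translation in $z$.

\subsection{Lemma.}\label{lift}
{\em (a) Every admissible curve $c$ is equivalent to one which has a lift. The
modification can be confined to arbitrarily small neighborhoods of the points
of $c\cap\G$.

(b) Let $F_s$ $(0\leq s\leq1)$ be a convex isotopy, and let $c_s\subset F_s$ be
a smooth family of admissible curves. If $c_0$ and $c_1$ are Legendrian, then
they are Legendrian isotopic in $M$.}

\begin{proof}
Fix an even bump function $b$ supported in $[-1,1]$, equal to $1$ near $0$ and
non-increasing on $[0,1]$. Then
$$\kappa:=\int_{-1}^1\frac{b'(w)}{w}\,dw\neq0.$$
In a box around a point of $c\cap\G$, the curve is a graph $y=\psi(x)$.
Subtract $\psi'(0)\,x\,b(x/\epsilon)$ from $\psi$, with $\epsilon$ small. Doing
this at every point of $c\cap\G$ achieves (i).

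Next, at one such point on each component, add $a\delta\, b(x/\delta)$ to
$\psi$. This preserves (i). By (\ref{box}) it changes the integral in (ii) by
$a\kappa$, independently of $\delta$. Choose $a$ so that the integral becomes
zero. Then choose $\delta$ so small that the curve stays embedded and the
change lies in the prescribed neighborhood. This proves (a).

For (b), choose the invariant neighborhoods and the boxes smoothly in $s$. The
numbers $\psi'(0)$ and $a$ then depend smoothly on $s$. By compactness,
$\epsilon$ and $\delta$ can be taken independent of $s$. For $s=0,1$ we have
$\psi'(0)=0$ and $a=0$, so $c_0$ and $c_1$ are not modified, and they are their
own lifts. The lifts of the modified curves form the Legendrian isotopy.
\end{proof}

\subsection{Definition.}\label{Lambda}
Let $c\subset F$ be admissible. Move the pair $(F,c)$ by a convex isotopy,
keeping the curve admissible, until the curve is Legendrian. We denote the
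resulting Legendrian isotopy class by $\Lambda(F,c)$.

Such a motion exists by \ref{lift}(a). Indeed, a lift lies on the graph of a
function $h:F\to\R$, and the graphs of $sh$ $(0\leq s\leq1)$ form a convex
isotopy. By \ref{lift}(b), the class $\Lambda(F,c)$ is well defined, and it is
invariant under equivalence of curves and under convex isotopy.

\subsection{Lemma.}\label{finger}
{\em Let $c'$ be admissible. Take an arc from a point of $c'\setminus\G$ to a
point of $\G\setminus c'$, with interior disjoint from $c'\cup\G$. Let $c$ be
obtained by pushing a finger of $c'$ along this arc and slightly across $\G$,
so that two new intersection points appear. Then $\Lambda(F,c)$ is a
stabilization of $\Lambda(F,c')$.}

\begin{proof}
Take a small box $Q$ around the end of the arc. Push $c'$ along the arc,
without reaching $\G$, until $c'\cap Q$ is a segment $\{x=x_0\}$ with
$x_0\neq0$. By \ref{lift}(a), after changing $c'$ outside $Q$, we may assume
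that it has a lift.

In $Q\times\R$ consider the front projection to the $(z,y)$-plane, for which
$x=-dy/dz$. The front of the lift is a straight segment of slope $-x_0$. Insert
in it a zigzag along which $y$ is strictly monotone, whose two cusps have
horizontal tangents, and whose slopes stay in the range allowed by $Q$. This is
a stabilization.

Project the new Legendrian arc to $Q$. The projection is injective, since $y$
is monotone. The function $x$ vanishes on it exactly at the two cusps, and
these zeros are simple. Thus the stabilized link is a lift of a curve
equivalent to $c$.
\end{proof}

\section{Bigons and destabilizations}

\subsection{Definition.}\label{bigon}
A {\em bigon} of a convex surface $F$ is a component of $F_-$ which is a disc
bounded by one arc of $\G$ and one arc of $\partial F$. Note that we consider
only the negative side.

For a set $\calb$ of bigons, remove from $F$ a thin regular neighborhood of the
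union of $\partial F$ with the members of $\calb$. Denote what remains by
$F_\calb$, and its oriented boundary by $c_\calb$. The curve $c_\calb$ is
admissible provided that, for each $i$, fewer than $n_i$ members of $\calb$ lie
on the $i$-th boundary component. We write $c_B$ for $c_{\{B\}}$.

\subsection{Lemma.}\label{count}
{\em A convex surface $F$ has at least $k(F)$ bigons.}

\begin{proof}
Put $n=\sum n_i$. The dividing set consists of $n$ arcs and some circles, hence
$\chi(F_+)+\chi(F_-)=\chi(F)+n$. Together with \ref{prop}(2) this gives
$2\chi(F_-)-n=k(F)$.

For a component $R$ of $F_-$, let $e(R)$ be the number of arcs in
$R\cap\partial F$. These numbers add up to $n$. Therefore
$$k(F)=\sum_R\big(2\chi(R)-e(R)\big).$$
A summand is positive only if $R$ is a disc with $e(R)\leq1$. The case $e(R)=0$
is excluded by \ref{prop}(3). If $e(R)=1$, then $R$ is a bigon and the summand
equals $1$.
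\end{proof}

\subsection{Lemma.}\label{destab}
{\em (a) $\Lambda(F,c_\varnothing)$ is the class of $\partial F$.

(b) If $B\notin\calb$ is a bigon and $c_{\calb\cup\{B\}}$ is admissible, then
$$\Lambda(F,c_\calb)=S_-\,\Lambda(F,c_{\calb\cup\{B\}}),$$
where the stabilized component is the one next to $B$.}

\begin{proof}
(a) By \ref{collar} we may assume that $F$ is collared. Then we can take
$c_\varnothing$ to consist of circles $\rho=\mathrm{const}$.

(b) Up to equivalence, $c_\calb$ arises from $c_{\calb\cup\{B\}}$ by pushing a
finger across the dividing arc of $B$. By \ref{finger}, the first link is a
stabilization of the second one inside $F\times\R$.

It remains to find the sign. The bundle $\xi$ is trivial over $F\times\R$, so
the two rotation numbers can be compared using the surfaces $F_\calb$ and
$F_{\calb\cup\{B\}}$. Their positive parts are homeomorphic, and the negative
part of $F_\calb$ has one additional disc. By \ref{prop}(2), the stabilization
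lowers $\rot$ by one.
\end{proof}

In the rest of this section $\partial F$ is a knot, and $\tb(\partial F)=-n$.

\subsection{Proposition.}\label{D}
{\em Let $F$ be convex with $k(F)\geq3$, and let $B$ be one of its bigons. Then
the Legendrian isotopy class
$$D(F):=\Lambda(F,c_B)$$
does not depend on $B$, and it depends only on the weak isotopy class of $F$.}

\begin{proof}
By \ref{count} there are at least three bigons, hence $n\geq3$. So if
$B'\neq B$ is another bigon, the curves $c_B$, $c_{B'}$ and $c_{\{B,B'\}}$ are
all admissible. By \ref{destab}(b),
$$\Lambda(F,c_B)=S_-\,\Lambda(F,c_{\{B,B'\}})=\Lambda(F,c_{B'}).$$
Thus $D(F)$ is well defined. By \ref{Lambda} it is invariant under convex
isotopy. All the surfaces in a sequence given by \ref{discr} have the same
value of $k$. Hence it remains to compare the two ends of a bypass layer.

We use the notation of \ref{bypass}. The dividing set of $F\times\{0\}$ cuts
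$U$ into four pieces with alternating signs. Therefore $U$ meets at most two
components of $F_-$, and some bigon $B$ is disjoint from $U$. The dividing sets
of the two ends agree outside $U$, so $B$ is a bigon of both.

Choose $c_B$ disjoint from $U$. By \ref{lift}(a) we may also assume that it has
a lift. Over $F\setminus U$ the contact structure is invariant under all
translations in $z$, so all the translates of this lift are Legendrian. A
translate lying in $\{z<0\}$ represents $D(F\times\{0\})$, and a translate
lying in $\{z>1\}$ represents $D(F\times\{1\})$. Hence the two classes
coincide.
\end{proof}

The next statement shows that every negative destabilization is visible in
every isotopy class of Seifert surfaces.

\subsection{Proposition.}\label{every}
{\em Let $L_1$ be a Legendrian knot with $\tb(L_1)<0$. Let $\Sigma$ be a
Seifert surface whose boundary is Legendrian isotopic to $S_-(L_1)$. Then
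$\Sigma$ is weakly isotopic to a convex surface $F'$ with a bigon $B$ such that
$\Lambda(F',c_B)$ is the class of $L_1$.}

\begin{proof}
First we make a local construction, which does not depend on $\Sigma$. Fix a
standard tube $V$ of $L_1$, and let $A=\{z=0,\ \rho\geq0\}$ be its collar. Take
a circle $c'=\{\rho=\rho_0\}$ in the interior of $A$, and a small box $Q$
centered at a point of $c'\cap\G$. Inside $Q$, push a finger from the positive
part of $c'$ into $\{\rho<\rho_0\}$ and then across $\G$. Call the new
curve $c$.

Apply the proof of \ref{lift}(a) inside $Q$. Outside $Q$ the curve is already
Legendrian, so we obtain a lift $L^*$ which agrees with $c'$ there. The maps
$(x,y,z)\mapsto(\epsilon x,\epsilon^2y,\epsilon z)$ preserve the contact
structure (\ref{box}). Using them we shrink the modification until
$L^*\subset V$.

The knot $L^*$ is the graph over $c$ of a small function $h$ supported in $Q$.
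Let $A'$ be the graph of $h$ over the part of $A$ between $c$ and $\partial V$.
It is transverse to $\partial_z$, and it agrees with $A$ near $\partial V$.
There is a diffeomorphism $\phi$ of $M$, supported in $V$, with $\phi(A)=A'$
and $\phi(L_1)=L^*$.

Now let $F$ be any convex Seifert surface of $L_1$ which is collared with
respect to $V$. Then
$$F':=\phi(F)=(F\setminus A)\cup A'$$
is a convex Seifert surface of $L^*$, and the tip of the finger is a bigon $B$
of $F'$. The curve $c_B$ is equivalent to a circle $\{\rho=\rho_1\}$, with
$\rho_1>\rho_0$, which misses $Q$. This circle is Legendrian, and it is
Legendrian isotopic to $L_1$. Hence $\Lambda(F',c_B)$ is the class of $L_1$. In
particular, by \ref{destab}, $L^*$ represents $S_-(L_1)$.

After an ambient contact isotopy we may therefore assume that
$\partial\Sigma=L^*$. By \ref{prop}(1), the Seifert surface $\phi^{-1}(\Sigma)$
of $L_1$ is isotopic, relative to $L_1$, to a surface $F$ as above. Then
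$\Sigma$ is isotopic to $F'$ relative to $L^*$.
\end{proof}

\section{From transverse knots back to Legendrian knots}

\noindent We can now prove the main theorem. Its part (c) is Theorem 1.

\subsection{Theorem.}\label{main}
{\em Let $L$ be a Legendrian knot in a closed tight contact 3-manifold
$(M,\xi)$, and let $\Sigma$ be a Seifert surface of $L$.

(a) If $k(\Sigma)\geq2$, then $L$ is Legendrian isotopic to $S_-(L_1)$ for some
Legendrian knot $L_1$.

(b) If $k(\Sigma)\geq3$, then $L_1$ is unique up to Legendrian isotopy.

(c) Assume that the Euler class of $\xi$ is torsion, and let $\calk$ be a
null-homologous knot type of genus $g$. Then
$S_-:\Leg(\calk,t,r)\to\Leg(\calk,t-1,r-1)$ and the push-off
$\Leg(\calk,t,r)\to\Tr(\calk,t-r)$ are surjective for $r\leq-2g$, and bijective
for $r\leq-2g-1$.}

\begin{proof}
{\bf (a)} By (\ref{ben}), $\tb(L)=-n$ with $n\geq2$. Hence $\Sigma$ is isotopic
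to a convex surface $F$. By \ref{count} it has a bigon $B$, and $c_B$ is
admissible since $n\geq2$. By \ref{destab}, $L$ represents
$S_-\Lambda(F,c_B)$.

\vspace{2mm}

\noindent {\bf (b)} Assume that $L$ is Legendrian isotopic to both $S_-(L_1)$
and $S_-(L_2)$. By (\ref{ben}), $\tb(L_j)\leq-2$. By \ref{every}, there are
convex surfaces $F_1'$ and $F_2'$, both weakly isotopic to $\Sigma$, such that
$D(F_j')$ is the class of $L_j$. By \ref{D}, these classes are equal.

\vspace{2mm}

\noindent {\bf (c)} A knot in $\Leg(\calk,t-1,r-1)$ has a Seifert surface
$\Sigma$ of genus $g$, for which $k(\Sigma)=2-2g-r$. So (a) and (b) give the
assertions about $S_-$. By \ref{efm}, the set $\Tr(\calk,t-r)$ is the direct
limit of the sequence
$$\Leg(\calk,t,r)\xrightarrow{\ S_-\ }\Leg(\calk,t-1,r-1)
\xrightarrow{\ S_-\ }\cdots.$$
All these maps are surjective if $r\leq-2g$, and bijective if $r\leq-2g-1$.
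\end{proof}

Corollary 1 follows at once: after the indicated number of stabilizations the
rotation number is at most $-2g-1$, and there the push-off is injective.

\subsection{Example.}\label{sharp}
Let $\calk$ be the $(2,-2g-1)$ torus knot in the standard sphere, with
$g\geq1$. Its genus is $g$. By \cite{EH}, it has a Legendrian representative
with maximal $\tb$ and with $\rot=1-2g$. This knot is not a stabilization.
Hence $S_-$ need not be surjective for $r=2-2g$.

\subsection{Remark.}\label{strip}
Reversing the orientation of a knot changes the sign of $\rot$ and exchanges
$S_+$ with $S_-$. So $S_+$ is bijective on $\Leg(\calk,t,r)$ for $r\geq2g+1$.
Thus the whole Legendrian classification of $\calk$ is determined by its part
in the strip $|r|\leq2g+1$.

\vspace{2mm}

Next we turn to links.

\subsection{Proposition.}\label{links}
{\em Let $T$ be a transverse link with $\mu$ components in the standard contact
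3-sphere, which has a Seifert surface of Euler characteristic $\chi$. Then $T$
is transversely isotopic to the push-off of a Legendrian link with
$$\rot=\chi-\mu,\qquad \tb=\slk(T)+\chi-\mu.$$}

\begin{proof}
Consider the Legendrian links whose push-off is $T$ and for which all the
numbers $n_i$ of \ref{prop} are at least $1$. Such links exist by \ref{efm}.
Choose one of them, $L$, with $\sum n_i$ minimal. Let $F$ be a convex Seifert
surface of $L$ with $\chi(F)=\chi$.

Suppose that a bigon $B$ lies on a component with $n_i\geq2$. Then $c_B$ is
admissible, and by \ref{destab} the link $L$ is a negative stabilization of
$\Lambda(F,c_B)$. This contradicts the minimality.

A component with $n_i=1$ carries at most one bigon. So $F$ has at most $\mu$
bigons, and \ref{count} gives $\rot(L)\geq\chi-\mu$. Now stabilize $L$
negatively until equality holds.
\end{proof}

\subsection{Fact. Grid diagrams.}\label{grid}
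A grid (or rectangular) diagram $G$ of size $N$ defines a Legendrian link $L_G$
in the standard sphere. The diagram turned by a right angle defines a
Legendrian link $L_G^*$ of the mirror type. We use the following two results.

{\em (a) \cite{Ma} \ $\tb(L_G)+\tb(L_G^*)=-N$.

(b) \cite[Theorem 7]{DP1} \ If $L$ and $L^*$ are Legendrian links of mutually
mirror types, then there is a grid diagram $G$ such that $L_G$ is Legendrian
isotopic to $L$, and $L_G^*$ is Legendrian isotopic to $L^*$.}

\subsection{Proof of Theorem 2.}\label{fin}
Fix a Legendrian link $L^*$ of type $\calk^*$ with maximal $\tb$. Let $T$ be a
transverse link of type $\calk$ with $\slk(T)=s$, and let $L$ be the Legendrian
link given by \ref{links}. By \ref{grid}, $L$ is represented by a grid diagram
of size
$$-\tb(L)-\tb(L^*)=\mu-\chi-s-\overline{\tb}(\calk^*)=N.$$
An oriented grid diagram of size $N$ is given by two permutations of $N$
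letters. It determines $L$, and hence $T$. \qed

\section{Cyclic branched coverings}

\noindent The $n$-fold cyclic covering of the standard sphere branched along a
transverse knot $T$ carries a natural contact structure $\xi_n(T)$, cf.
\cite{HKP}. To deduce Corollary 2, we recover the classical invariants of $T$
from this covering, up to finitely many choices. Both ingredients are known.

\subsection{Fact. The knot type.}\label{type}
{\em For a fixed $n\geq2$, a closed 3-manifold $Y$ is the $n$-fold cyclic
branched covering of only finitely many knot types in $S^3$.}

\vspace{2mm}

This is a standard consequence of the orbifold theorem \cite{BP}; see \cite{Pa}
for a survey of the subject. We recall how it is obtained. The covering of a
connected sum is the connected sum of the coverings. The covering of a
non-trivial prime knot is irreducible and different from $S^3$, by the
equivariant sphere theorem and the Smith conjecture \cite{MB}. So it is enough
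to consider prime knots and irreducible $Y$. There are three cases.

If $Y$ is hyperbolic or spherical, then the deck group is conjugate into the
isometry group of $Y$. This is a compact Lie group, so it has finitely many
conjugacy classes of elements of order $n$.

If $Y$ is Seifert fibered with infinite fundamental group, then by \cite{Du}
the knot is a torus knot, a Montesinos knot (with $n=2$), or the figure eight
knot (with $n=3$). The Seifert invariants of $Y$ leave finitely many choices.

Otherwise $Y$ is Haken and not Seifert fibered. Then it carries only finitely
many actions of ${\mathbb Z}_n$ up to conjugation \cite{Zi}.

\subsection{Fact. The self-linking number.}\label{d3} \cite{HKP,It}
{\em Let $T$ be a transverse knot of type $\calk$. Then the Euler class of
$\xi_n(T)$ vanishes, and its three-dimensional invariant is
$$d_3(\xi_n(T))=-\frac34\sum_{\omega^n=1}\sigma_\omega(\calk)
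-\frac{n-1}{2}\,\slk(T)-\frac n2,$$
where the $\sigma_\omega$ are the Levine--Tristram signatures.}

\subsection{Proof of Corollary 2.}\label{cov}
Fix a closed contact 3-manifold $(Y,\eta)$, and consider the transverse knots
$T$ whose $n$-fold covering is contactomorphic to it. By \ref{type}, they belong
to finitely many oriented knot types. In each of these types, $d_3(\eta)$
determines $\slk(T)$, by \ref{d3} and since $n\geq2$. By Theorem 2, there are
only finitely many transverse isotopy classes with this type and this
self-linking number. \qed

\end{document}
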